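\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tf}{\textsc{f}}
\newcommand{\kk}{\mathsf k}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\gep}{\varepsilon}
\newcommand{\gl}{\lambda}

\title{The localization transition of the disordered pinning model has a universal scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the pinning model with loop exponent $1+\alpha$ in an i.i.d.\ environment of fixed strength, in the regime where disorder shifts the critical point $h_c$. The environment is assumed to have a positive density. We prove that in a window of width $(\log N)^{-3}$, at distance of order $(\log N)^{-2}$ from $h_c$, the partition functions and the polymer measure of a system of size $N$ converge to a random continuum limit. This limit is universal: it depends only on $\alpha$ and on the position in the window, and not on the law or the strength of the disorder. We deduce an asymptotic equivalent for the free energy,
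$$\tf(h_c+u)\sim C_\star\, e^{-K_\star/\sqrt u}\qquad\text{as } u\downarrow0 .$$
\end{abstract}

\maketitle

\section{Introduction}

Near a continuous phase transition the correlation length is much larger than the lattice spacing, and a system observed at that length is expected to forget its microscopic definition. To prove this, one must locate a critical window, show that the rescaled system converges inside it, and show that a whole class of models has the same limit. For disordered polymers this has been done when the strength of the disorder is sent to zero with the size of the system \cite{AKQ,CSZ16,CSZ23}. At fixed strength there is no small parameter, and the critical point is not even known.

\medskip

Lacoin \cite{L25} recently obtained information near such an unknown critical point. For the directed polymer in dimension $d\ge3$, he proved that the free energy vanishes faster than any power of the distance to criticality. He then asked for an asymptotic equivalent of the free energy, and for a near-critical regime with a nontrivial limit. We answer both questions for the other standard polymer model with a localization transition, the pinning model, in which the disorder sits on a line. The polymer with bulk disorder is not treated here.

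\subsection{The disordered pinning model and its free energy}

Let $K$ be a positive probability on $\{1,2,\dots\}$ such that, for some $\alpha,\kappa,c_K>0$,
\begin{equation}\label{hypK}
K(n)=\kk(n)\big(1+O(n^{-\kappa})\big),\qquad \kk(x):=c_Kx^{-(1+\alpha)} .
\end{equation}
Let $(\omega_n)_{n\in\mathbb Z}$ be i.i.d.\ centered variables such that
\begin{equation}\label{hypw}
\omega_0\text{ has all exponential moments and a positive continuous density on }\mathbb R .
\end{equation}
Fix $\beta>0$ and set $\zeta_n:=e^{\beta\omega_n+h}$ for $h\in\mathbb R$. A \emph{path} is a finite nonempty set $\tau=\{\tau_0<\dots<\tau_m\}\subset\mathbb Z$, and its \emph{jumps} are the differences $\tau_l-\tau_{l-1}$. Its weight is
$$\mathsf w(\tau):=\prod_{l=0}^m\zeta_{\tau_l}\prod_{l=1}^mK(\tau_l-\tau_{l-1}).$$
Let $G(i,j)$ be the total weight of the paths from $i$ to $j$. The partition functions with pinned ends and with free ends are
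$$Z_{i,j}:=G(i,j)/\zeta_i,\qquad Z_n:=Z_{0,n},\qquad A_n:=\sum_{1\le i\le j\le n}G(i,j).$$
The polymer measure $\mathbf P_{N,h}$ gives probability $\mathsf w(\tau)/A_N$ to each path $\tau\subset[1,N]$. The annealed critical point is $h_a:=-\log\E[e^{\beta\omega_0}]$. We collect earlier results in two theorems.

\begin{thmx}[\cite{A08,AZ,BL,DGLT,G07,GLT,T08}]
The free energy $\tf(h):=\lim\frac1n\log Z_n$ exists almost surely and in $L^1$. It is nonnegative and convex, and there is $h_c\in[h_a,0]$ such that $\tf(h)>0$ if and only if $h>h_c$. If $\alpha\ge1/2$, then $h_c>h_a$ for every $\beta>0$. If $\alpha<1/2$, then $h_c>h_a$ for large $\beta$ and $h_c=h_a$ for small $\beta$.
\end{thmx}

\begin{thmx}[\cite{CdH,GT}]\label{thmB}
There is $C$ such that $\tf(h_c+u)\le Cu^2$ for $u\in[0,1]$.
\end{thmx}

Since $Z_n\le A_n$ and $Z_{n+1}\ge c\,\kk(n)^2\zeta_{n+1}(1+A_n)$, we also have $\tf=\lim\frac1n\log(1+A_n)$. Throughout the paper we assume that disorder is relevant, in the sense that
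\begin{equation}\label{hyprel}
h_c>h_a .
\end{equation}

\subsection{Predictions for the critical behavior}

Theorem \ref{thmB} is not expected to be sharp. Tang and Chat\'e \cite{TC}, and then Derrida and Retaux \cite{DR}, studied hierarchical approximations of the model and found the renormalization equations of Kosterlitz \cite{K74}. This led to the prediction that $\log\tf(h_c+u)$ behaves like a multiple of $u^{-1/2}$. A different argument gave $u^{-1}$ \cite{M17}. For the toy recursion of \cite{DR}, the exponent $1/2$ was proved in \cite{CDDHLS}, and a continuous-time version was solved in \cite{HMP}. Essential singularities were also obtained for a copolymer model with $\alpha=0$ \cite{BGL}.

These works focus on the free energy, and the toy recursion has no spatial structure. We are not aware of a prediction for the scaling limit of the polymer itself. The continuum pinning model of \cite{CSZ16} is a different object, obtained for $\alpha\in(1/2,1)$ by letting $\beta$ tend to $0$.

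\subsection{Our contribution}

We construct the near-critical scaling limit at fixed $\beta$ and prove that it is universal. Once long jumps are forbidden, the partition function is almost exactly a stable variable. The index and the scale of this variable are the only memory of the microscopic model. We follow them as longer jumps are allowed, to one order beyond the Kosterlitz equations. This precision is enough to compare two different models block by block.

We borrow three ideas from \cite{L25} and \cite{JL}: the critical point is recognized through a tail exponent, sums of point-to-point partition functions are controlled by their maximum, and environments are compared in a stochastic order. We also use the rare stretch strategy of \cite{GT} and the fractional moment criterion of \cite{DGLT}. Section \ref{secstable} is a uniform and quantitative version of the renewal theory of Kesten and Goldie \cite{Go,Ke}.

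\section{Results}

\subsection{The scaling limit and its universality}

For real $N\ge1$, we encode all partition functions in a random measure on $\Delta:=\{(x,y)\in\mathbb R^2:x\le y\}$,
$$\cZ_{N,h}:=\kk(N)\sum_{i\le j}G(i,j)\,\delta_{(i/N,\,j/N)} .$$

\begin{theorem}\label{main}
For each $\alpha>0$ there is a family $(\cZ^\vartheta)_{\vartheta>0}$ of random Radon measures on $\Delta$, whose laws depend only on $\alpha$ and $\vartheta$, with the following property. For all $K$, $\omega$ and $\beta$ satisfying \eqref{hypK}--\eqref{hyprel}, and every sequence $(h_N)$ such that $N\tf(h_N)\to\vartheta$, the measure $\cZ_{N,h_N}$ converges in law to $\cZ^\vartheta$ for the vague topology.
\end{theorem}

The limit is stationary, and its restrictions to squares $I\times I$ with disjoint $I$ are independent. The next result shows that it is random and almost surely nonzero, and that distinct $\vartheta$ give distinct laws. We set $q_c:=1/(1+\alpha)$.

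\begin{proposition}\label{limitprop}
As $T\to\infty$, we have $\frac1T\E\log\big(1+\cZ^\vartheta((0,T]^2)\big)\to\vartheta$. As $T\downarrow0$,
$$\Big(\frac{(\log T)^2}{2\,\Gamma(1-q_c)\,T}\Big)^{1+\alpha}\cZ^\vartheta\big((0,T]^2\big)$$
converges in law to the positive stable variable with Laplace transform $\exp(-\gl^{q_c})$.
\end{proposition}

\begin{corollary}\label{polymer}
In the setting of Theorem \ref{main}, regard the law of $\tau/N$ under $\mathbf P_{N,h_N}$ as a random probability on the nonempty closed subsets of $[0,1]$, with the Hausdorff metric. It converges in law, and the limit depends only on $\alpha$ and $\vartheta$.
\end{corollary}

\subsection{An equivalent for the free energy}

\begin{theorem}\label{equiv}
Under \eqref{hypK}--\eqref{hyprel} there are $C_\star,K_\star\in(0,\infty)$ such that
$$\lim_{u\downarrow0}e^{K_\star/\sqrt u}\,\tf(h_c+u)=C_\star .$$
\end{theorem}

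This is finer than the prediction for $\log\tf$. In particular, there is no power-law prefactor. The two constants depend on the model, and they locate the window of Theorem \ref{main}:
$$h_N=h_c+\frac{K_\star^2}{(\log N)^2}+\frac{2K_\star^2\log(\vartheta/C_\star)+o(1)}{(\log N)^3}.$$

\subsection{Open questions}

\subsubsection*{Discrete environments} The density in \eqref{hypw} is used only in Lemma \ref{renewal}, where it excludes oscillations of a tail. We expect that it can be dispensed with.

\subsubsection*{Bulk disorder} The questions of \cite{L25} should have similar answers for the directed polymer in dimension $d\ge3$, with $1+\frac2d$ in place of $q_c$. Our estimates use $q_c<1$ throughout and do not cover that case.

\subsection{Organization of the paper}

Section \ref{secexp} introduces the tail exponent. Section \ref{secmain} deduces both theorems from Propositions \ref{stable}, \ref{flow} and \ref{compare}. These are proved in Sections \ref{secstable}, \ref{secflow} and \ref{seccomp}, the last two by means of an expansion established in Section \ref{secjump}. Proposition \ref{limitprop} and Corollary \ref{polymer} are proved in Section \ref{secaux}.

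\subsection{Notation}

The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, may depend on $K$, $\beta$ and the law of $\omega$. They do not depend on $h$ or on the scales. We write $G(I,J):=\sum_{i\in I,j\in J}G(i,j)$. A superscript $t\in\mathbb N\cup\{\infty\}$ means that only jumps of length at most $t$ are allowed, so that $K$ is replaced by $K_t:=K\mathbf 1_{[1,t]}$. We set $\bar K_t(n):=\sup_{m\ge n}K_t(m)$, and we fix $C_K\geq 1$ such that $\bar K_t\le C_KK_t$ for all $t$.

For a random variable $Y\ge0$ and $\gamma\in(0,1)$, let
$$\psi(Y):=\E[1-e^{-Y}],\qquad [Y]_\gamma:=\sup_{\gl>0}\gl^{-\gamma}\,\E[1\wedge\gl Y].$$
Both functionals are monotone and subadditive, as is $Y\mapsto\E[Y^\gamma]$. The function $\gl\mapsto\psi(\gl Y)$ is concave, and $\frac12\E[1\wedge Y]\le\psi(Y)\le\E[1\wedge Y]$. For independent $Y,Y'$ and $\gamma<q<1$,
\begin{equation}\label{weak}
[YY']_\gamma\le[Y]_\gamma\,\E[Y'^\gamma],\qquad [Y]_\gamma\le[Y]_q^{\gamma/q},\qquad \E[Y^\gamma]\le\tfrac q{q-\gamma}[Y]_q^{\gamma/q}.
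\end{equation}
We use Harris' inequality in the form $\E[e^{-Y-Y'}]\ge\E[e^{-Y}]\,\E[e^{-Y'}]$, valid when $Y,Y'$ are increasing functions of independent variables.

\section{Connection between the free energy and the tail exponent}\label{secexp}

\subsection{The tail exponent} We define
$$q_t=q_t(h):=\max\big\{\gamma\in[0,1]:\ \E[(Z^t_n)^\gamma]\le1\text{ for all }n\big\}.$$

\begin{lemma}\label{expo}
\begin{itemize}
\item[(i)] For $w\ge1$, $\P(\sup_nZ^t_n>w)\le w^{-q_t}$. If $\gamma\le1$ and $\sup_n\E[(Z_n^t)^\gamma]<\infty$, then $\gamma\le q_t$.
\item[(ii)] $q_t(h)$ is nonincreasing in $h$ and $t$, it tends to $q_\infty(h)$ as $t\to\infty$, and $1/q_t$ is convex in $h$.
\item[(iii)] $q_\infty=1$ if and only if $h\le h_a$, and $q_\infty=0$ if $h>h_c$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $Z^t_{n+m}\ge Z^t_nZ^t_{n,n+m}$, with independent factors. Moments are therefore supermultiplicative, and a bounded sequence of moments is bounded by $1$. Restarting at successive passage times gives
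\begin{equation}\label{restart}
\P\big(\max_{n\le km}Z^t_n>w^k\big)\ge\P\big(\max_{n\le m}Z^t_n>w\big)^k .
\end{equation}
The left side is at most $km\,w^{-kq_t}$, and (i) follows by letting $k\to\infty$. In (ii), use $Z_n^t=Z_n$ for $n\le t$. Convexity follows from H\"older's inequality, since $\log Z^t_n$ is convex in $h$. For (iii), $\E[Z_n]$ is the homogeneous partition function with reward $h-h_a$, which is bounded exactly when $h\le h_a$. If $h>h_c$, then $\E\log Z_n>0$ for some $n$, and Jensen's inequality gives $q_\infty=0$.
\end{proof}

\subsection{Sums are controlled by maxima}

A \emph{source} is a summable function $f\ge0$ on $\{1,2,\dots\}$. It drives the process
$$Y_n=Y_n(f):=\sum_{i=1}^nf(i)G^t(i,n)=\zeta_n\Big(f(n)+\sum_{k<n}Y_kK_t(n-k)\Big),$$
with $Y_n=0$ for $n\le0$. We set $\Sigma(f):=\sum_nY_n$ and $T_w:=\inf\{n:Y_n>w\}$. For any stopping time $T$ of $(\omega_n)_{n\ge1}$, the event $\{n\le T\}$ is independent of $\zeta_n$. Summing the recursion thus gives
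\begin{equation}\label{overshoot}
\E\sum_{n\le T}Y_n\le\E[\zeta_1]\Big(\sum_nf(n)+\E\sum_{n<T}Y_n\Big).
\end{equation}
By \eqref{hyprel} we have $q_\infty(h_c)<1$, so the next lemma applies in particular to $\theta=1$.

\begin{lemma}\label{basic}
Let $\theta\in(q_\infty(h_c),1]$. There are $t_0,u_0,C>0$ such that for $|h-h_c|\le u_0$ and $t_0\le t\le\infty$, for every source, every bounded stopping time $T$, and all $N,w>0$,
\begin{align}
\E\sum_{n<T}Y_n^\theta&\le C\,\E\max_{T-t_0\le n<T}Y_n^\theta,\label{b1}\\
\E\Big[1\wedge\sum_{n\le N}Y_n^\theta\Big]&\le C\,\E\Big[1\wedge\max_{n\le N}Y_n^\theta\Big],\label{b2}\\
\E\sum_{n<T_w}Y_n^\theta&\le Cw^\theta\,\P(T_w<\infty).\label{b3}
\end{align}
\end{lemma}

\begin{proof}
We can choose $t_0$ and $C'$ such that $\chi_n:=Z^\theta_{n,n+t_0}\wedge C'$ has mean larger than $2$ at $h_c$, and hence near $h_c$. This variable is independent of $(\omega_k)_{k\le n}$, and $Y_n^\theta\chi_n\le Y^\theta_{n+t_0}$. Therefore
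$$2\,\E\sum_{n<T}Y_n^\theta\le\E\sum_{n<T}Y_n^\theta\chi_n\le\E\sum_{n<T}Y_n^\theta+C'\,\E\sum_{T-t_0\le n<T}Y_n^\theta ,$$
which gives \eqref{b1}. The choice $T=T_1\wedge(N+1)$ gives \eqref{b2}. The choice $T=T_w\wedge N$ first shows that $\sum_n\E[Y_n^\theta;n<T_w]$ converges. The contribution of $\{T_w>N\}$ to the right side of \eqref{b1} then vanishes as $N\to\infty$, which gives \eqref{b3}.
\end{proof}

\subsection{The exponent at the critical point}

Cut the line into blocks of length $n$. Let $R:=\kk(n)A_n$ and $\pi:=\P(R\ge R_0)$, and keep only the paths that visit exactly the blocks whose copy of $R$ is at least $R_0$. A jump between blocks $k$ apart has weight at least $c\,\kk(n)k^{-(1+\alpha)}$, and $k$ has mean $1/\pi$. The law of large numbers and Jensen's inequality give
\begin{equation}\label{rare}
n\,\tf(h)\ge\E[\log R;\,R\ge R_0]-\pi\big(C+(1+\alpha)\log(1/\pi)\big).
\end{equation}

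\begin{lemma}\label{critexp}
We have $q_\infty(h_c)=q_c$, and $q_\infty(h)>q_c$ for $h<h_c$.
\end{lemma}

\begin{proof}
Suppose that $q_\infty(h_c)<\gamma<q_c$. Then $\sup_n Z_n$ has an infinite moment of order less than $\gamma$, so $\P(\max_{n\le m}Z_n>w)\ge w^{-\gamma}$ for some $m$ and $w>1$. By \eqref{restart}, $\P(A_{km}\ge w^k)\ge w^{-k\gamma}$. For large $k$, \eqref{rare} with $n=km$ and $R_0=\kk(n)w^k$ gives $\tf(h_c)>0$, which is false.

Suppose now that $q_c<\gamma<q_\infty(h_c)<\theta\le1$. Apply \eqref{b2} to the source $\gl K$ and integrate against $\gl^{-1-\gamma}d\gl$. This gives $\E[(\sum_n Z_n^\theta)^{\gamma/\theta}]<\infty$, so that $U_N:=\sum_{n\le N}\E[Z_n^\gamma]\le CN^{1-\gamma/\theta}$ by H\"older's inequality. Set
$$\rho_m:=\E[\zeta_1^\gamma]\sum_{0\le i<m\le j}\E[Z_i^\gamma]K(j-i)^\gamma .$$
Then $\sum_{m\le N}\rho_m\le CU_N\sum_{k\le N}k^{1-\gamma/q_c}$, which is $o(N)$ if $\gamma$ and $\theta$ are close enough to $q_\infty(h_c)$. Hence some $\rho_m$ is less than $1$ at $h_c$, and by continuity also at some $h>h_c$. Decomposing over the jump which crosses $m$ gives $U_N\le U_{m-1}+\rho_mU_N$. Thus $q_\infty(h)\ge\gamma$, contradicting Lemma \ref{expo}(iii).

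The last claim follows from the convexity of $1/q_\infty$ and from $q_\infty(h_a)=1$.
\end{proof}

From now on $p:=\frac9{10}(1+\alpha)$, and $\theta\in(q_c,1)$ is fixed with $p\theta<1$. We choose $t_0,u_0$ so that Lemma \ref{basic} holds for the exponents $\theta$ and $1$. A pair $(h,t)$ is \emph{admissible} if
$$|h-h_c|\le u_0,\qquad t_0\le t<\infty,\qquad \tfrac34q_c\le q_t(h)\le\tfrac12(q_c+\theta).$$

\subsection{Decomposition into cells}

To absorb short jumps between adjacent intervals, we give extra weight to paths that start or end near the boundary:
$$B_\ell:=\sum_{1\le i\le j\le\ell}\Big(\frac\ell i\Big)^pG(i,j)\Big(\frac\ell{\ell+1-j}\Big)^p .$$
Cut the line into \emph{cells} of length $\ell$, and let $B^{(k)}$ be the copy of $B_\ell$ in cell $k$. These variables are i.i.d. Since $K(i+j-1)\le C(ij)^{-(1+\alpha)/2}$, the paths that visit exactly the cells of $J=\{k_0<\dots<k_m\}$ have total weight at most
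\begin{equation}\label{cell}
U_J:=B^{(k_0)}\prod_{i=1}^mC\,\kk\big((k_i-k_{i-1})\ell\big)B^{(k_i)} .
\end{equation}

\begin{lemma}\label{weighted}
Let $|h-h_c|\le u_0$ and $\frac12q_c\le\gamma\le\frac12(q_c+\theta)$. If $\E[(\kk(\ell)A_{2\ell})^\gamma]\le1$, then $[B_\ell]_\gamma\le C[A_{2\ell}]_\gamma$ and $\E[B_\ell^\gamma]\le C\,\E[A_{2\ell}^\gamma]$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. Let $\phi(x):=1\wedge x^\theta$. Take intervals $I\subset[1,2\ell]$ and $J$, with $|J|=m'\le\ell$. Let $U'$ be uniform on at least $\ell$ integers, with $\max J+U'\le2\ell$. We have $G(I,J+U')^\theta\le\sum_{n\in J+U'}G(I,n)^\theta$, and each $n$ lies in $J+U'$ with probability at most $m'/\ell$. Jensen's inequality and \eqref{b2} give
$$\E\,\phi\big(\gl(\ell/m')^{1/\theta}G(I,J+U')\big)\le C\,\E\,\phi\big(\gl G(I,[1,2\ell])\big).$$
By reflection, the same holds for the first argument of $G$. Apply both bounds, shifting $[1,m]$ by $U$ uniform in $[1,\ell]$, and $(-m',0]$ by an independent $U'$ uniform in $[1,2\ell]$. The difference $U'-U$ takes each value in $[1,\ell]$ with probability $1/(2\ell)$. By translation invariance, for $V$ uniform in $[1,\ell]$ and $m,m'\le\ell$,
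\begin{align*}
\E\,\phi\big(\gl(\ell^2/mm')^{1/\theta}G([1,m],(V-m',V])\big)&\le C\,\E\,\phi(\gl A_{2\ell}),\\
\E\,\phi\big(\gl(\ell/m)^{1/\theta}G([1,m],[1,\ell])\big)&\le C\,\E\,\phi(\gl A_{2\ell}).
\end{align*}
Let $\mathcal N(Y)$ denote either $[Y]_\gamma$ or $\E[Y^\gamma]$. The first is comparable to $\sup_\gl\gl^{-\gamma}\E\phi(\gl Y)$, and the second to $\int\E\phi(\gl Y)\gl^{-1-\gamma}d\gl$. Sum over dyadic $m,m'$ and use $p<1/\theta$. We get $\mathcal N(B_V)\le C\mathcal N(A_{2\ell})$, and the same bound for the versions $B^\leftarrow,B^\rightarrow$ of $B_\ell$ that carry only one of the two weights.

To remove the randomness of $V$, cut $[1,\ell]$ at a point $v\in[\ell/3,2\ell/3]$:
$$B_\ell\le C\big(B^\leftarrow+B^\rightarrow+\kk(\ell)B_vB'_{\ell-v}\big),$$
where $B'_{\ell-v}$ is an independent copy of $B_{\ell-v}$. By Markov's inequality, $\E[(\kk(\ell)B_{\ell-v})^\gamma]\le C$ for at least half of these $v$. Choose $v$ uniformly among them and apply \eqref{weak}.
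\end{proof}

\section{Proof of Theorems \ref{main} and \ref{equiv}}\label{secmain}

\subsection{The starting idea: two running parameters}

Suppose that jumps longer than $t$ are forbidden. Then $A^t_n$ is a sum of contributions from distant favorable regions, and for $n\gg t$ it is close to a stable variable of index $q_t$. We call $r_t$ its intensity per unit length. The effect of longer jumps is governed by
\begin{equation}\label{defab}
b_t:=\frac{q_t}{q_c}-1,\qquad a_t:=\frac{c_1(q_t)}{q_c}\,r_t\,t\,\kk(t)^{q_t},\qquad\text{where } c_1(q):=\frac q{\Gamma(1-q)} .
\end{equation}
For all $x>0$ we then have
\begin{equation}\label{scaling}
r_t\,x\,\kk(x)^{q_t}=\frac{q_c}{c_1(q_t)}\,a_t\,(x/t)^{-b_t}.
\end{equation}
In the time $\log t$, these parameters follow $\dot b=-a$, $\dot a=-ab$ to leading order. At $h_c$ they converge to $(0,0)$. Slightly above $h_c$ they pass close to the origin, and then leave it along a curve which does not depend on the model.

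At scale $e^{-S}$ times the correlation length, a small dilation changes $a_t$ by a relative amount of order $1/S$. So if the blocks of two models agree up to a relative error $o(1/S)$, each model is dominated by a slight dilation of the other. This forces their limits to coincide.

\subsection{Three key estimates}

Let $O^t:=\sum_{i\le0<j}G^t(i,j)$ be the weight of the paths that cross a given edge.

\begin{proposition}\label{stable}
For each admissible $(h,t)$ there is $r=r_t(h)\in[c/t,C]$ with the following properties, where $q=q_t(h)$. For $n\ge t$ we have $[A^t_n]_q\le Crn$. If $\sigma\ge C$, $n\ge te^\sigma$ and $\sigma\le-\log(rt\gl^q)\le e^{\sqrt\sigma}$, then
$$-\log\E\big[e^{-\gl A_n^t}\big]=rn\gl^q\big(1+O(e^{-c\sqrt\sigma})\big),\qquad \psi(\gl O^t)\le Ce^{-c\sqrt\sigma}\,rn\gl^q .$$
For each large $t$, the functions $q_t$ and $r_t$ are continuous at $h_c$.
\end{proposition}

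\begin{proposition}\label{flow}
There are $C^1$ functions $\mathsf a,\mathsf b$, depending only on $\alpha$, such that as $S\to\infty$
$$\mathsf a(S)\sim2S^{-2},\qquad(\log\mathsf a)'(S)\sim-2/S,\qquad\mathsf b(S)\sim-2/S,\qquad\mathsf b'(S)\sim2S^{-2},$$
and there are constants $C_0,K_\star>0$, depending on the model, for which the following holds. Set $\xi=\xi(h):=C_0\exp(K_\star/\sqrt{h-h_c})$. If $S\ge C$, $h\downarrow h_c$ and $t/\xi\to e^{-S}$, then eventually $(h,t)$ is admissible and
$$a_t=\mathsf a(S)\big(1+O(S^{-3/2})\big),\qquad b_t=\mathsf b(S)+O(S^{-5/2}).$$
\end{proposition}

For a function $\varphi$ on $[0,1]^2$ and a measure $\cZ$, we write $\cZ(\varphi):=\int_{(0,1]^2}\varphi\,d\cZ$.

\begin{proposition}\label{compare}
Consider two models satisfying \eqref{hypK}--\eqref{hyprel} with the same $\alpha$. In model $i$, let $h_i$ decrease to the critical point and let $N_i/\xi_i(h_i)\to\vartheta_i$, where $0<\vartheta_1<\vartheta_2<\infty$. Then for every positive Lipschitz function $\varphi$ on $[0,1]^2$,
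$$\limsup\psi\big(\cZ^{(1)}_{N_1,h_1}(\varphi)\big)\le\liminf\psi\big(\cZ^{(2)}_{N_2,h_2}(\varphi)\big).$$
\end{proposition}

\subsection{Convergence at the scale $\xi$}

Let $\gamma:=q_c/2$ and $\ell:=\lfloor e^{-S}\xi\rfloor$, with $S$ a large constant. Let $R_k:=\kk(\ell)B^{(k)}$, for cells of length $\ell$. Apply Propositions \ref{stable} and \ref{flow} with $t=2\ell$, then \eqref{weak} and Lemma \ref{weighted}. They show that, for $h$ close to $h_c$, $\E[R_k^\gamma]$ is as small as we wish if $S$ is large. By \eqref{cell},
\begin{equation}\label{tight}
\E\big[(\kk(\ell)A_{T\ell})^\gamma\big]\le\E\prod_{k\le T}(1+CR_k)^\gamma\le2^T .
\end{equation}
Hence $\cZ_{\xi,h}$ is tight as $h\downarrow h_c$. A subsequential limit $\cZ$ is invariant in law under diagonal translations. It therefore gives almost surely no mass to a given horizontal or vertical line.

Let $D_\vartheta\cZ$ be the measure $E\mapsto\vartheta^{-(1+\alpha)}\cZ(\vartheta E)$. If $N/\xi\to\vartheta$ along the subsequence, then $\cZ_{N,h}(\varphi)$ converges in law to $D_\vartheta\cZ(\varphi)$, and the latter is continuous in probability in $\vartheta$. Let $\cZ'$ be a subsequential limit for the same model or for another one. Proposition \ref{compare} gives $\psi(D_{\vartheta_1}\cZ(\varphi))\le\psi(D_{\vartheta_2}\cZ'(\varphi))$ for $\vartheta_1<\vartheta_2$. By continuity and symmetry,
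$$\psi(D_\vartheta\cZ(\varphi))=\psi(D_\vartheta\cZ'(\varphi))$$
for all $\vartheta$ and $\varphi$. These Laplace functionals determine the law on every square. Thus $\cZ_{\xi,h}$ converges in law to a limit $\cZ$ which depends only on $\alpha$.

\subsection{Convergence of the free energy}

Let $n=T\ell$ with $T\ge2$. By \eqref{rare} with $R_0=1$,
\begin{equation}\label{Flow}
n\,\tf(h)\ge\E\log(1+\kk(n)A_n)-C .
\end{equation}
For an upper bound, let $w(i):=1\vee(\ell/i)^p$ and $B^*:=\sum_{1\le i\le j\le n}w(i)G(i,j)w(n+1-j)$. A jump between different blocks of length $n$ has weight at most $C\kk(\ell)$ times the corresponding two factors $w$. Hence $n\tf\le\E\log(1+C\kk(\ell)B^*)$.

From a path in $[1,n]$, split off the maximal run of visited cells $1,2,\dots,m$, and the analogous run at the right end. The remaining part is joined to these runs by jumps longer than $\ell$. Therefore
$$1+C\kk(\ell)B^*\le C\,DD'\,(1+\kk(\ell)A_n),\qquad D:=\sum_{m=0}^T\prod_{k\le m}CR_k ,$$
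where $D'$ is the mirror image of $D$. Since $\E[D^\gamma]\le2$, we obtain with \eqref{Flow} that
$$\big|n\,\tf(h)-\E\log(1+\kk(\xi)A_n)\big|\le C\log T .$$
Let $h\downarrow h_c$, using \eqref{tight} for uniform integrability, and then let $T\to\infty$. We find
\begin{equation}\label{deff}
\lim_{h\downarrow h_c}\xi(h)\tf(h)=\mathbf f:=\lim_{T\to\infty}\tfrac1T\,\E\log\big(1+\cZ((0,T]^2)\big)<\infty .
\end{equation}

To see that $\mathbf f>0$, use Proposition \ref{stable} with $t=\ell$. For large $T$, the law of $A^\ell_n/(rn)^{1/q}$ is close to the standard stable law, uniformly in $h$. Since $b_\ell\le-1/S$, \eqref{scaling} shows that $\kk(n)(rn)^{1/q}\to\infty$ as $T\to\infty$, again uniformly. So the right side of \eqref{Flow} exceeds $1$ for some fixed $T$.

This proves Theorem \ref{equiv}, with $C_\star=\mathbf f/C_0$. The constant $\mathbf f$ depends only on $\alpha$, and $N\tf(h_N)\to\vartheta$ means that $N/\xi(h_N)\to\vartheta/\mathbf f$. Theorem \ref{main} follows, with $\cZ^\vartheta:=D_{\vartheta/\mathbf f}\cZ$.\qed

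\section{Proof of Proposition \ref{stable}}\label{secstable}

In this section $(h,t)$ is admissible, $q=q_t(h)$, and $\Psi(f):=\psi(\Sigma(f))$. The function $\Psi$ is monotone and subadditive.

\subsection{Bounds up to constants}

\begin{lemma}\label{tails}
We have $\P(\sup_n Z^t_n>w)\asymp w^{-q}$ for $w\ge1$, and $\Psi(\gl K_t)\asymp1\wedge\gl^q$ for $\gl>0$. If $\gamma=q-\gep\in[q/2,q)$, then $\E[(O^t)^\gamma]\le C\gep^{-C}\,\E[A_t^\gamma]$.
\end{lemma}

\begin{proof}
Let $\Sigma:=\sum_{n\ge0}Z_n^t=1+\Sigma(K_t)$. Lemma \ref{expo} and \eqref{b3} give $\E[\Sigma\wedge w]\le Cw^{1-q}$ for $w\ge1$. This gives the upper bounds in the first claim, and $\E[\Sigma^{q-\gep}]\le C/\gep$.

Let $I_k:=((k-1)t,kt]$ and $\pi_k(\gamma):=\E[(C_K\sum_{j\in I_k}Z_j^t)^\gamma]$. A path cannot skip an interval $I_k$. Decomposing at its last point in $I_k$ and using $\bar K_t\le C_KK_t$, we get $\pi_{k+l}\le\pi_k\pi_l$. H\"older's inequality gives $\sum_{k\le N}\pi_k\le CN^{1-\gamma}\E[\Sigma^\gamma]$. Hence
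\begin{equation}\label{open}
\E[\Sigma^\gamma]<\infty\iff\pi_k(\gamma)<1\text{ for some }k,
\end{equation}
and this is an open condition on $(h,\gamma)$. For $\gamma=q-\gep$, all the $\pi_k$ are at most $C/\gep$, and $\pi_k\le\frac12$ for some $k\le C\gep^{-1/\gamma}$. Thus $\sum_k k\pi_k\le C\gep^{-C}$. The same decomposition gives $\E[G^t(I_k,I_l)^\gamma]\le\E[A_t^\gamma]\pi_{l-k}$ for $k<l$. Summing over $k\le0<l$ gives the bound on $O^t$.

Since \eqref{open} is open, $\E[\Sigma^\gamma]\to\infty$ as $\gamma\uparrow q$. Let $M:=\sum_{n\le T_w}Z_n^t$, so that $\E[M]\le Cw^{1-q}$ by \eqref{overshoot} and \eqref{b3}. On $\{T_w<\infty\}$ we have $\Sigma\le C_KM\Sigma'$, where $\Sigma'$ is a copy of $\Sigma$ independent of the past. So
$$\E[\Sigma^\gamma]\le\E[M]+C_K\,\E[M^q;T_w<\infty]\,\E[\Sigma^\gamma].$$
Letting $\gamma\uparrow q$ gives $C_K^{-1}\le\E[M^q;T_w<\infty]\le\E[M]^q\,\P(T_w<\infty)^{1-q}$. Hence $\P(T_w<\infty)\ge cw^{-q}$, which gives both lower bounds.
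\end{proof}

\subsection{A uniform renewal theorem}

\begin{lemma}\label{renewal}
For each source $g\le\bar K_t$ there is $V(g)$ such that, for all $\gl\in(0,1]$,
$$|\gl^{-q}\Psi(\gl g)-V(g)|\le Ce^{-c\sqrt{\log(1/\gl)}}.$$
\end{lemma}

\begin{proof}
\emph{Step 1: good times.} Let $M_n:=1+\sum_{k\le n}Y_k(g)$. After time $n$, the process is driven by the source
$$g_n(j):=g(n+j)+\sum_{k\le n}Y_kK_t(n+j-k),\qquad\text{and}\qquad Y_nK_t\le g_n\le M_n\bar K_t .$$
Call $n$ \emph{good} if $Y_n\ge\eta M_n$, where $\eta>0$ is a small constant. At a good time, $g_n/M_n$ belongs to $\cG:=\{g:\eta K_t\le g\le\bar K_t\}$. If $T$ is the minimum of $N$ and the first good time, \eqref{b1} gives $\E[M_{T-1}]-1\le C\eta\,\E[M_{T-1}]$. We fix $\eta$ with $C\eta\le\frac12$. By \eqref{overshoot} and the strong Markov property, if $T'$ is the first good time after a stopping time $T$, then
\begin{equation}\label{good}
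\E[M_{T'}]\le C\,\E[M_T].
\end{equation}
Here and below, stopping times may be infinite. For any of them,
\begin{equation}\label{harm}
0\le\Psi(\gl g)-\E[\Psi(\gl g_T);T<\infty]\le\gl\,\E[M_T].
\end{equation}
Suppose that $g\in\cG$, that $T$ is good when finite, and that $\E[M_T]<\infty$. Dividing by $\gl^q$ and letting $\gl\to0$, we get from Lemma \ref{tails}
\begin{equation}\label{unit}
\E[M_T^q;T<\infty]\asymp1 .
\end{equation}

Fix $\mu\in[\frac12,1)$. Let $R_+$ and $R_-$ be the supremum and the infimum of $\Psi(\mu\gl g)/\Psi(\gl g)$ over $g\in\cG$ and $\gl\le\gl_1$, where $\gl_1\le1$. Set $\mathrm{osc}(\gl_1):=R_+-R_-$. In Steps 2 and 3 we show that, for $\gl_0=\gl_1e^{-x}$ with $x\ge C$,
\begin{equation}\label{osc}
\mathrm{osc}(\gl_0)\le(1-c)\,\mathrm{osc}(\gl_1)+Ce^{-cx}.
\end{equation}
Let $W$ be either of the functions $\Psi(\mu\,\cdot)-R_-\Psi$ and $R_+\Psi-\Psi(\mu\,\cdot)$. For $g\in\cG$ we have $W(\gl g)\ge0$ if $\gl\le\gl_1$, and $|W(\gl g)|\le C\gl^q$ always. Hence
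\begin{equation}\label{negpart}
W(\gl g)\ge W(\gl g)_+-C\gl\gl_1^{q-1}\qquad\text{for all }\gl>0 .
\end{equation}

\emph{Step 2: a minorization.} Let $B$ be a constant, $\gl\in[\gl_0,B\gl_0]$ and $g\in\cG$. We have $g_1=\zeta_1g(1)K_t+g'$ with $g'\le C_KK_t$. In the environment after time $1$, run the sources $f:=K_t$ and $g'$ separately. Let $Y$, $M$ and the good times now refer to $f$.

We have $f_{n+1}(j)=f_n(j+1)+Y_{n+1}K_t(j)$, and the same recursion holds for $g'$. For $j\le t$, the ratio $g'_{n+1}(j)/f_{n+1}(j)$ is therefore an average of the ratios $g'_n/f_n$ at $j+1$ and at $1$. The second has weight at least $\eta/C_K$ if $n+1$ is good. So the intervals spanned by these ratios are nested, and they shrink by a factor $1-\eta/C_K$ at each good time. At the $k$-th good time $T$ we get
$$\rho f_T\le g'_T\le(\rho+Ce^{-ck})f_T ,$$
where $\rho\in[0,C_K]$ and $(\rho,f_T)$ is independent of $\zeta_1$. By \eqref{good}, $\E[M_T]\le C^k$. Take $k=\lfloor c'x\rfloor$ with $c'$ small. Then \eqref{harm}, \eqref{unit}, \eqref{negpart} and the subadditivity of $\Psi$ give
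$$W(\gl g)\ge\E[W(Uf_T)_+;T<\infty]-C\gl^qe^{-cx},\qquad U:=\gl(\zeta_1g(1)+\rho).$$
By \eqref{hypw}, the conditional density of $U$ is at least $c/\gl_0$ on $J:=[2C_KB\gl_0,4C_KB\gl_0]$. The last expectation is therefore at least $c\gl_0^{-1}\int_J\E[W(uf_T)_+;T<\infty]\,du$, which depends neither on $\gl$ nor on $g$.

The two choices of $W$ add up to $\mathrm{osc}(\gl_1)\Psi$. By \eqref{harm}, one of them thus satisfies
\begin{equation}\label{minor}
W(\gl g)\ge\big(c\,\mathrm{osc}(\gl_1)-Ce^{-cx}\big)\gl^q
\end{equation}
for all $g\in\cG$ and all $\gl\in[\gl_0,B\gl_0]$.

\emph{Step 3: smaller values of $\gl$.} Let $g\in\cG$ and $w:=\gl_0/\gl\ge1$. For the source $g$, let $T$ be the first good time after $T_w$. By \eqref{overshoot}, \eqref{b3} and \eqref{good}, $\E[M_T]\le Cw^{1-q}$. It follows that $\E[M_T^q;M_T>Bw]\le CB^{q-1}$. By \eqref{unit}, we can fix $B$ so that
$$\E[M_T^q;\ T<\infty,\ w\le M_T\le Bw]\ge c .$$
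By \eqref{harm} and \eqref{negpart}, $W(\gl g)\ge\E[W(\gl g_T)_+;T<\infty]-C\gl^qe^{-(1-q)x}$. So \eqref{minor} extends to all $\gl\le\gl_0$, with other constants. This proves \eqref{osc}.

\emph{Step 4: conclusion.} Iterating \eqref{osc} $\lfloor x\rfloor$ times gives $\mathrm{osc}(e^{-x^2})\le Ce^{-cx}$. So the ratio $\Psi(\mu\gl g)/\Psi(\gl g)$ converges as $\gl\to0$. Its limit must be $\mu^q$, because $\Psi(\mu^jK_t)\asymp\mu^{jq}$. The bounds are uniform in $\mu$, and summing them over dyadic values of $\gl$ proves the lemma for $g\in\cG$. For general $g$, apply \eqref{harm} at the first good time. The event $\{M_T>\gl^{-1/2}\}$ contributes only $O(\gl^{(1-q)/2})$.
\end{proof}

\subsection{From one starting point to an interval}

Let $\Sigma_n:=\Sigma(\mathbf 1_{[1,n]})$. We claim that there is $v(n)>0$ such that
\begin{equation}\label{flat}
\psi(\gl\Sigma_n)=v(n)\gl^q\big(1+O(e^{-c\sqrt x})\big)\qquad\text{whenever } x:=-\log(v(n)\gl^q)\ge C .
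\end{equation}
For this source, Lemma \ref{tails} gives $\P(T_{2w}<\infty)\ge c\,\P(T_w<\infty)$. For small $\pi$ we can thus choose $w$ with $\P(T_w<\infty)\in[c\pi,\pi]$. By \eqref{b3}, $\E[\Sigma_n\wedge w]\le Cw\pi$. Since $\Sigma_n\ge\sum_{k\le n}\zeta_k$, this forces $n\wedge w\le Cw\pi$, and so $n\le Cw\pi$. Then \eqref{overshoot} shows that $M:=\sum_{k\le T_w}Y_k$ has mean at most $Cw\pi$.

The source after time $T_w$ is $Mg+f'$, where $wK_t\le Mg\le M\bar K_t$ and $f'\le\mathbf 1_{[1,n]}$. Therefore
$$0\le\psi(\gl\Sigma_n)-\E[\Psi(\gl Mg);T_w<\infty]\le\gl\,\E[M]+\pi\,\psi(\gl\Sigma_n).$$
Let $v_\pi:=\E[M^qV(g);T_w<\infty]\asymp w^q\pi$. For $\gl w\le\pi$, apply Lemma \ref{renewal} on $\{M\le w/\sqrt\pi\}$, and use the bound on $\E[M]$ on the complement. This gives
$$\psi(\gl\Sigma_n)=v_\pi\gl^q\big(1+O(e^{-c\sqrt{\log(1/\pi)}})\big).$$
Hence $v(n):=\lim_{\gl\to0}\gl^{-q}\psi(\gl\Sigma_n)$ exists, and it equals $v_\pi$ up to the same relative error. The choice $\pi=e^{-x/3}$ proves \eqref{flat}. In particular $[\Sigma_n]_q\le Cv(n)$.

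Let $n\ge t$. The variable $A^t_n$ dominates a sum of $\lfloor n/t\rfloor$ copies of $A_t$, so concavity gives $\E[A_t^\gamma]\le C(t/n)^\gamma\E[\Sigma_n^\gamma]$. Lemma \ref{tails} and \eqref{weak}, with $\gamma=q-1/x$, now give
\begin{equation}\label{overflow}
\psi(\gl O^t)\le Cx^C(t/n)^{q/2}\,v(n)\gl^q .
\end{equation}
The difference $\Sigma_n-A_n^t$ is bounded by a copy of $O^t$. So \eqref{flat} holds for $A_n^t$, with this additional error.

The function $v$ is nondecreasing and subadditive, and $v(1)\asymp1$. Set $r:=\lim v(n)/n=\inf v(n)/n$. The variable $\Sigma_{2n}$ dominates the sum of two independent copies of $A_n^t$. Taking $x=\log(n/t)$, we deduce that
$$v(2n)\ge2v(n)\big(1-Ce^{-c\sqrt{\log(n/t)}}\big)\qquad\text{for }n\ge Ct .$$
By iteration, $v(n)=rn(1+O(e^{-c\sqrt{\log(n/t)}}))$ for these $n$. It follows that $c/t\le r\le C$, and that $[A^t_n]_q\le Cv(n)\le Crn$ for $n\ge t$.

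For $n_0:=t\lfloor e^{\sigma/2}\rfloor$ and $\gl$ as in the proposition, \eqref{flat} and \eqref{overflow} give the required estimates, both for $A^t_{n_0}$ and for $\Sigma_{n_0}$. They extend to $n\ge te^\sigma$. Indeed $-\log\E[e^{-\gl A_n^t}]$ is superadditive in $n$ by independence, and $-\log\E[e^{-\gl\Sigma_n}]$ is subadditive by Harris' inequality.

Finally, fix a large $t$. By \eqref{open}, the convex function $1/q_t$ is finite near $h_c$, and hence continuous there. The estimate just proved, with $\gl=e^{-3\sigma/q_c}$ and $\sigma\to\infty$, shows that $r_t$ is a uniform limit of continuous functions near $h_c$.\qed

\section{The effect of one long jump}\label{secjump}

In this section $(h,t)$ is admissible, $(q,r,a,b)$ are the parameters at scale $t$, and $a$ is smaller than a small constant $a_0$. We take an integer $L$ and a real $X$, and assume that
\begin{equation}\label{setup}
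\sigma:=\log L\in\big[\tfrac12|\log a|^3,\,2|\log a|^3\big],\qquad b\ge-1/\sigma,\qquad\sigma\le X\le a^{-2/3}.
\end{equation}
A quantity is \emph{negligible} if it is $O(e^{-c\sqrt\sigma})$, which is smaller than any power of $a$. We set
$$\gamma:=q-\tfrac1X,\qquad\rho:=a\sigma X,\qquad m(n):=(rn)^{\gamma/q},\qquad\|Y\|:=\max\big([Y]_\gamma,\ \E[Y^\gamma]/X\big).$$
The functional $\|\cdot\|$ is subadditive and homogeneous of degree $\gamma$, and $\|YY'\|\le X\|Y\|\|Y'\|$ for independent factors. For $n,n'\in[t/4,4tL^4]$, \eqref{scaling} and \eqref{setup} give
\begin{equation}\label{mfacts}
m(n)/m(n')\asymp n/n',\qquad\kk(n)^\gamma m(n)\le Ca .
\end{equation}

\subsection{A priori bounds}

\begin{lemma}\label{apriori}
For $t\le n\le tL^4$ we have $\|B_n\|\le Cm(n)$ and $\|A_n-A_n^t\|\le C\rho\,m(n)$. Moreover $q_{tL^3}\ge\gamma$.
\end{lemma}

\begin{proof}
Suppose that $\|B_\ell\|\le Cm(\ell)$ for some $\ell\geq t/4$, and cover $[1,n]$ by cells of length $\ell$, where $\ell\le n\le2tL^4$. By \eqref{mfacts}, $\sum_{k\le n/\ell}\kk(k\ell)^\gamma Xm(\ell)\le C\rho$. Hence the variables \eqref{cell} satisfy
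\begin{equation}\label{sumJ}
\sum_{|J|=j}\|U_J\|\le Cm(n)(C\rho)^{j-1}.
\end{equation}
The hypothesis holds for $\ell=\lfloor t/2\rfloor$, by Proposition \ref{stable}, \eqref{weak} and Lemma \ref{weighted}. Summing over $j\ge1$ gives $\|A_n\|\le Cm(n)$ for $n\le2tL^4$, and Lemma \ref{weighted} then bounds $\|B_n\|$. A path with a jump longer than $t$ visits at least two cells, so the sum over $j\ge2$ bounds $\|A_n-A_n^t\|$. When jumps are at most $tL^3$, the same geometric series shows that the paths from a given point have a total weight with finite moment of order $\gamma$. This gives the last claim.
\end{proof}

For a variable $Y\ge0$ with an independent copy $Y'$, define
$$\Gamma_Y(u,v,w):=\E\big[e^{-uY-vY'}\big(1-e^{-wYY'}\big)\big].$$

\begin{lemma}\label{gamma}
Let $\|Y\|,\|\tilde Y\|\le m$, $\gep\le1$ and $u,v,w>0$.
\begin{itemize}
\item[(i)] If $Y\le\tilde Y$ and $\|\tilde Y-Y\|\le\gep m$, then $|\Gamma_Y-\Gamma_{\tilde Y}|\le C\gep Xm^2w^\gamma$.
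\item[(ii)] If $|\psi(\mu Y)-\psi(\mu\tilde Y)|\le\gep m\mu^\gamma$ for all $\mu>0$, the same bound holds with $\gep^{1-\gamma}$ in place of $\gep$.
\end{itemize}
\end{lemma}

\begin{proof}
We replace one variable at a time. It suffices to show that $\E[e^{-uY}(1-e^{-zY})]$ changes by at most $C\gep mz^\gamma$ in case (i), and $C\gep^{1-\gamma}mz^\gamma$ in case (ii). We then take $z=wY'$ and integrate.

In (i), with $\delta:=\tilde Y-Y$, the integrand changes by at most
$$1\wedge z\delta+(1\wedge u\delta)\,e^{-uY}(zY)^\gamma\le1\wedge z\delta+(1\wedge u\delta)(z/u)^\gamma .$$
In (ii), the quantity equals $\psi((u+z)Y)-\psi(uY)$. If $z\ge\gep u$, use the hypothesis. Otherwise, concavity bounds it by $mu^{\gamma-1}z\le\gep^{1-\gamma}mz^\gamma$, and likewise for $\tilde Y$.
\end{proof}

\subsection{The expansion}

Let $\ell:=tL$ and $n:=tL^4$, and cut $[1,n]$ into cells of length $\ell$. Let $\Lambda$ be a function on $[1,n]^2$ with values in $[\gl/\chi,\gl]$, equal to a constant $\Lambda_{kl}$ on the product of cells $k$ and $l$. Write $G^{t'}(\Lambda):=\sum_{i,j} G^{t'}(i,j)\Lambda(i,j)$. Let $\Xi$ be the stable variable with $\E[e^{-\mu\Xi}]=e^{-r\ell\mu^q}$.

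\begin{proposition}\label{onejump}
Assume that $P:=rn\gl^q\in[e^{-X},1]$ and that $tL^2\le t_1\le t_2\le\infty$. Set $w_{kl}:=\Lambda_{kl}\,\kk((l-k)\ell)$. Then, with a constant that also depends on $\chi$,
$$\psi(G^{t_2}(\Lambda))-\psi(G^{t_1}(\Lambda))=\sum_{t_1<(l-k)\ell\le t_2}\Gamma_\Xi(\Lambda_{kk},\Lambda_{ll},w_{kl})+O\big(P\rho(\rho+P)\big).$$
\end{proposition}

\begin{proof}
We have $\gl^\gamma m(n)\asymp P$. Lemma \ref{apriori}, \eqref{mfacts} and \eqref{sumJ} give
\begin{equation}\label{sums}
\sum_{|J|=j}\|\gl U_J\|\le CP(C\rho)^{j-1},\qquad\sum_{k<l}Xm(\ell)^2w_{kl}^\gamma\le CP\rho .
\end{equation}
The pairs for which $(l-k)\ell$ is within $\ell$ of $t_1$ or $t_2$ contribute $O(P\rho/L)$ to each quantity below, and we discard them. Let $A^{(k)}$ be the copy of $A_\ell$ in cell $k$, and put $Y_k:=\Lambda_{kk}A^{(k)}$ and $Y_{kl}:=w_{kl}A^{(k)}A^{(l)}$.

The left side of the statement is $\E[e^{-W_0}(1-e^{-W_1})]$, with $W_0:=G^{t_1}(\Lambda)$ and $W_1:=G^{t_2}(\Lambda)-W_0$. In $W_1$, the paths that visit exactly two cells contribute $\sum Y_{kl}$, up to a negligible relative error. The other paths contribute at most $\sum_{|J|\ge3}\gl U_J$. So we may replace $W_1$ by $\sum Y_{kl}$, at a cost $O(P\rho^2)$.

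Telescoping over the pairs gives
$$e^{-W_0}\big(1-e^{-\sum Y_{kl}}\big)=\sum_{k,l}e^{-Y_k-Y_l-W_{kl}}\big(1-e^{-Y_{kl}}\big),\qquad0\le W_{kl}\le C\sum_{J\not\subset\{k,l\}}\gl U_J .$$
The cost of dropping $W_{kl}$ is at most a constant times
$$\sum_{k,l}\sum_{J\not\subset\{k,l\}}\E\big[e^{-Y_k-Y_l}(1\wedge Y_{kl})(1\wedge\gl U_J)\big].$$
We bound this with \eqref{sums}, according to $J\cap\{k,l\}$.
\begin{itemize}
\item If the intersection is empty, then $Y_{kl}$ and $U_J$ are independent, and the total is $O(P^2\rho)$.
\item If it is $\{k,l\}$, then $|J|\ge3$, and the total is at most $\sum_{j\ge3}j^2CP(C\rho)^{j-1}=O(P\rho^2)$.
\item If it is $\{k\}$, we use $e^{-Y_k}(1\wedge Y_{kl})\le(\chi\,\kk((l-k)\ell)A^{(l)})^\gamma$. This bound is independent of $U_J$, and its expectations sum over $l$ to $O(\rho)$. Since $|J|\ge2$, the total is $O(P\rho^2)$. The case $\{l\}$ is symmetric.
\end{itemize}
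We have proved the statement with $\Gamma_{A_\ell}$ in place of $\Gamma_\Xi$. By Lemma \ref{apriori}, Lemma \ref{gamma}(i) and \eqref{sums}, replacing $A_\ell$ by $A^t_\ell$ costs $O(P\rho^2)$.

To pass to $\Xi$ we use Lemma \ref{gamma}(ii). With $z:=r\ell\mu^q$, we need $|\psi(\mu A^t_\ell)-\psi(\mu\Xi)|\,z^{-\gamma/q}$ to be negligible. For $z\in[e^{-X\sigma},e^{\sigma/2}]$, this follows from Proposition \ref{stable} applied with $\sigma/2$. For larger $z$, both terms are at most $1$. For smaller $z$, both are at most $Cz\le Ce^{-\sigma}z^{\gamma/q}$.
\end{proof}

\section{Proof of Proposition \ref{flow}}\label{secflow}

\subsection{One step of the flow}

Let $L(t):=\lceil\exp(|\log a_t|^3)\rceil$ and $y_t:=|b_t|+\sqrt{a_t}$.

\begin{lemma}\label{step}
There is a constant $c_3$, depending only on $\alpha$, such that the following holds. Let $(h,t)$ be admissible, with $a=a_t\le a_0$ and $b=b_t\ge-1/\sigma$, where $L=L(t)=e^\sigma$.
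\begin{itemize}
\item[(i)] For $t\le t'\le tL^3$, the pair $(h,t')$ is admissible, $0\le b-b_{t'}\le Ca\sigma$, and
$a_{t'}=a\,(t'/t)^{-b}(1+O(a\sigma^2))$.
\item[(ii)] If moreover $b\le1/\sigma$ and $tL^2\le t_1\le t_2\le2t_1\le tL^3$, then, with $v:=\log(t_2/t_1)$ and with subscripts $i$ standing for $t_i$,
\begin{equation}\label{fine}
\begin{split}
b_2&=b_1-a_1v+\tfrac12a_1b_1v^2+O(a_1y_1^{1.9}),\\
\log a_2&=\log a_1-b_1v+\tfrac12a_1v^2+c_3a_1v+O(a_1y_1^{0.9}).
\end{split}
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Take $X=2\sigma$ and $n=tL^4$, and let $\gl$ vary so that $P=rn\gl^q\in[L^{-2},L^{-1}]$. By Lemma \ref{apriori}, $(h,t')$ is admissible and $\psi(\gl A_n^{t'})=P(1+O(a\sigma^2))$.

Let $P':=r_{t'}n\gl^{q_{t'}}$. By Proposition \ref{stable}, $\psi(\gl A_n^{t'})=P'(1+O(P'))$ up to a negligible relative error, whenever $P'\in[L^{-3},1]$. By monotonicity in $\gl$, our values of $\gl$ are in this range. Thus $\log(P'/P)=O(a\sigma^2)$. This is an affine function of $\log\gl$, on an interval of length $\asymp\sigma$ which lies within distance $O(\sigma)$ of $\log\kk(t')$. Reading off its slope and its value at $\gl=\kk(t')$ proves (i).

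For (ii) we use Proposition \ref{onejump} with $\Lambda\equiv\gl$. Let $\kk=\kk(x)$ with $x\in[t_1,t_2]$. The quantities $r\ell\kk^q$, $r\ell\gl^q$ and $\gl/\kk$ are all negligible. We integrate first over one copy of $\Xi$, and then over the other using
$$(1+z)^q-1=c_1(q)\int_0^\infty(1-e^{-uz})e^{-u}u^{-1-q}\,du .$$
At each of the two steps we linearize an exponential. Up to negligible relative errors, this gives
$$\Gamma_\Xi(\gl,\gl,\gl\kk)=r\ell\gl^q\,\E\big[e^{-\gl\Xi}\big((1+\kk\Xi)^q-1\big)\big]=c_1(q)(r\ell)^2\gl^q\kk^q\int_0^\infty e^{-z\gl/\kk}\,\frac{(1+z)^q-1}{z^{1+q}}\,dz .$$
The last integral is $\log(\kk/\gl)+c_2(q)+O((\gl/\kk)^{q/2})$, where $c_2$ is a smooth function of $q$ alone. We sum over pairs of cells, and use \eqref{scaling} and (i):
$$\log\frac{r_2\gl^{q_2}}{r_1\gl^{q_1}}=q_ca_1\int_0^ve^{-b_1w}\Big(\log\frac{\kk(t_1)}\gl-\frac w{q_c}+c_2(q)\Big)dw+O(a^2\sigma^4).$$
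Both sides are affine in $\log\gl$, up to the error term. Comparing slopes gives the first line of \eqref{fine}. At $\gl=\kk(t_2)$, the left side equals
$$\log(a_2/a_1)+b_1v-\log\big(c_1(q_2)/c_1(q_1)\big),$$
and the right side equals $\frac12a_1v^2+q_cc_2(q_c)a_1v+O(a_1y_1^{0.9})$. This gives the second line, with $c_3=q_c\big(c_2-(\log c_1)'\big)(q_c)$.
\end{proof}

Within its error terms, \eqref{fine} is the time-$v$ flow of the system $\dot b=-a$, $\dot a=a(c_3a-b)$. This system conserves
$$\cE(a,b):=2ae^{c_3b}-H(b),\qquad H(b):=2\int_0^bze^{c_3z}dz=b^2+\tfrac23c_3b^3+O(b^4).$$
Call $t$ \emph{regular} if $(h,t)$ is admissible, $a_t<a_0$ and $|b_t|<a_t^{1/3}$. If all the integers in $[T_0,t_1]$ are regular and $t_1\ge T_0L(T_0)^2$, then \eqref{fine} holds at $t_1$. Indeed, by (i), the ranges in (ii) overlap for consecutive values of $t$. With $\cE_t:=\cE(a_t,b_t)$, we then have for $t\le t'\le2t$
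\begin{equation}\label{conserv}
b_t-b_{2t}\asymp a_t,\qquad|\cE_{t'}-\cE_t|\le Cy_t^{2.9}\,(b_t-b_{2t}).
\end{equation}
Below, these bounds are summed over powers of $2$, and $a_0$ is taken small enough.

\subsection{The trajectories}

\emph{A trapping region.} Suppose that $(h,t)$ is admissible, $a_t\le a_0$ and $b_t\ge a_t^{1/3}$. By Lemma \ref{step}(i), from $t$ to $tL(t)$ the quantity $a^{1/3}$ decreases by at least $ca^{2/3}$, while $b$ decreases by at most $Ca\sigma$. So the assumption persists, and $b-\frac12a^{1/3}$ increases. It follows that $q_\infty(h)>q_c$, and hence $h<h_c$.

\medskip

\emph{The critical trajectory.} At $h_c$ we have $b_t\downarrow0$. Also $\sum_nZ_n<\infty$ almost surely, by \eqref{b3} and Lemma \ref{expo}. The sum $\sum_{n<j\le2n}Z_j$ dominates a copy of $c\,\kk(n)A_n$, so $\kk(n)A_n\to0$ in probability. Proposition \ref{stable}, with $\sigma$ fixed and $n=t\lceil e^\sigma\rceil$, then gives $a_t\to0$.

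The trapping region is never entered, so all large $t$ are regular. Since $\cE_t\to0$, \eqref{conserv} gives $|\cE_t|\le C\sup_{t'\ge t}y_{t'}^{3.9}$. It follows that $\sup_{t'\ge t}y_{t'}\le Cb_t$, and that $x_t:=b_t/\sqrt{2a_t}\to1$.

\medskip

\emph{Nearby trajectories.} Fix a large $T_0$, and a power of two $T_1>T_0L(T_0)^3$, with $L(T_0)$ computed at $h_c$. By continuity, for $h$ close to $h_c$, all $t\in[T_0,T_1]$ are regular, $y_{T_1}$ is small and $x_{T_1}$ is close to $1$. Let $t_*$ be the first power of two $t\ge T_1$ such that $x_t\notin(\frac12,2)$. Up to $t_*$ we have $y_t\asymp b_t$, which decreases, so all these scales are regular.

If $t_*=\infty$, then $b_t\to0$ by \eqref{conserv}, and $h=h_c$ by Lemmas \ref{expo} and \ref{critexp}. We set
$$E=E(h):=\cE_{t_*}\quad\text{for }h\ne h_c,\qquad E(h_c):=0 .$$
Then $|E|\asymp b_{t_*}^2$. As $h\to h_c$ we have $t_*\to\infty$ by continuity, and hence $E\to0$. For $T_1\le t\le t_*$, summing \eqref{conserv} gives
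\begin{equation}\label{almost}
y_t^2\asymp|E|+b_t^2,\qquad\cE_t=E+O(y_t^{3.9}).
\end{equation}
These bounds extend beyond $t_*$ by induction, as long as the scales are regular. The reason is that $b$ is monotone, so its total variation on $[t_*,t]$ is at most $|b_t|+C\sqrt{|E|}$.

If $E<0$, \eqref{almost} keeps $b_t\ge c\sqrt{|E|}$, and regularity can be lost only by entering the trapping region. In either case $h<h_c$. If $E>0$, then $a_t\asymp E+b_t^2$, and the scales stay regular until $b_t$ reaches a fixed negative value $-b_*$. In that case $h>h_c$. Thus $E(h)$ has the sign of $h-h_c$.

\medskip

\emph{Travel times.} Consider scales in $[T_1,t_*]$ and, if $E>0$, also the later scales with $b_t\ge-b_*$. For these, $a_t\asymp y_t^2$. Let
$$\mathcal T_E(z):=\frac{2e^{c_3z}}{E+H(z)} .$$
By \eqref{fine} and \eqref{almost}, $\int_{b_{t'}}^{b_t}\mathcal T_E=\log(t'/t)+O(y_t^{1.9})$ for $t\le t'\le2t$. Moreover $y_t^{1.9}\le C\int_{b_{2t}}^{b_t}|z|^{-0.1}dz$. Hence, for all $t<t'$ in the range,
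\begin{equation}\label{time}
\log(t'/t)=\int_{b_{t'}}^{b_t}\mathcal T_E(z)\,dz+O\big(y_t^{0.9}+y_{t'}^{0.9}\big).
\end{equation}
For $z\ge b_{t_*}$ we have $\mathcal T_E(z)\asymp z^{-2}$ and $\mathcal T_E(z)=2z^{-2}-2Ez^{-4}+O(z^{-1}+E^2z^{-6})$. Integrating from the scale $T_1$ and inverting, we find that for $s:=\log t\in[\log T_1,\ c|E|^{-1/2}]$
\begin{equation}\label{expand}
b_t=\frac2s-\frac{Es}6+O\big(s^{-3/2}+E^2s^3\big),\qquad a_t\asymp s^{-2},\qquad E=\cE_t+O(s^{-3.9}).
\end{equation}

\subsection{The conserved quantity is linear in $h$}

\begin{lemma}\label{linear}
There is $\mathsf e>0$ such that $E(h_c+u)=\mathsf eu+O(|u|^{1.9})$ as $u\to0$.
\end{lemma}

\begin{proof}
We write $E(u)$ for $E(h_c+u)$.

\emph{Step 1: convexity.} By Lemma \ref{expo}, $q_c/q_t=1-b_t+O(s^{-2})$ is convex in $h$. Let $u_2=\mu u_1+(1-\mu)u_3$ with $\mu\in[0,1]$, and let $\bar E:=\max_i|E(u_i)|$. Using \eqref{expand} with $s\asymp\bar E^{-4/9}$, we get
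$$E(u_2)\le\mu E(u_1)+(1-\mu)E(u_3)+C\bar E^{10/9}.$$
Let $u>0$ be small. The triples $(0,u',u)$ give $E(u')\le2E(u)$ for $u'\le u$, and then $E(u/2)\le\frac12E(u)(1+CE(u)^{1/9})$. Iterating, we find $E(u)\le Cu$. The triple $(-u,0,u)$ then gives $|E(-u)|\le Cu$. Finally, $(-u,-u/2,0)$ gives $|E(-u/2)|\ge\frac12|E(-u)|(1-Cu^{1/9})$. Since $E(-u)\ne0$, we conclude that
\begin{equation}\label{nonzero}
\liminf_{j\to\infty}2^j|E(-2^{-j})|>0 .
\end{equation}

\emph{Step 2: smooth approximation.} Let $t=2^{2^j}$, $s=\log t$ and $v=v_j:=c's^{-2}$. By Step 1, if $c'$ is small, \eqref{expand} holds for $|u|\le2v$. For $i=3,4$, set
$$\psi_i(u):=s^2t^{i-2}\,\psi\big(\kk(t^i)A^t_{t^2}\big).$$
Proposition \ref{stable}, with $\sigma=s$, gives
$$\psi_i=\frac{q_c\,s^2a_t}{c_1(q_t)}\,e^{-(i-1)sb_t}\big(1+O(e^{-c\sqrt s})\big)\asymp1 .$$
So, up to $O(e^{-c\sqrt s})$, the quantities $sb_t$, $s^2a_t$ and $s^2\cE_t$ are smooth functions of $(\psi_3,\psi_4)$, with derivatives bounded uniformly in $s$.

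The variable $W(u):=\kk(t^i)A^t_{t^2}$ is a sum over paths of terms proportional to $e^{u|\tau|}$. Let $\langle\cdot\rangle$ be the associated average over paths, and let $\gamma=q_c/2$. By Jensen's inequality, $\langle(v|\tau|)^m\rangle\le C_m(W(u+v)/W(u))^\gamma$. Hence, for $m\ge1$,
$$|\partial_u^me^{-W}|\le C_m(1\wedge W)\langle|\tau|^m\rangle\le C_mv^{-m}\min\big(W(u+v),\,W(u+v)^\gamma\big).$$
The last minimum has expectation at most $Cs^{-2}t^{2-i}$, by the bound on $[A_n^t]_q$ at $h_c+u+v$. Thus $|\psi_i^{(m)}|\le C_mv^{-m}$ on $[-v,v]$. With \eqref{expand}, we obtain smooth functions $\varphi_j$ on $[-v_j,v_j]$ such that
$$E=\varphi_j+O(v_j^{1.95}),\qquad|\varphi_j^{(m)}|\le C_mv_j^{1-m}\quad\text{for all }m .$$

\emph{Step 3: conclusion.} We have $v_{j+1}=v_j/4$ and $\varphi_{j+1}-\varphi_j=O(v_j^{1.95})$. Interpolating with a derivative of high order gives $|(\varphi_{j+1}-\varphi_j)^{(m)}|\le Cv_j^{1.9-m}$ for $m\le2$. Hence $\varphi_j'(0)=\mathsf e+O(v_j^{0.9})$ for some $\mathsf e$, and $|\varphi_j''|\le Cv_j^{-0.1}$. Taylor's formula, for $v_{j+1}\le|u|\le v_j$, gives the expansion. By \eqref{nonzero} and the sign of $E$, we have $\mathsf e>0$.
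\end{proof}

\subsection{The outgoing trajectory}

Let $\Theta(z):=\frac2z-\frac23c_3\log|z|$. Since $\mathcal T_0=-\Theta'+O(1)$, \eqref{time} shows that $\log t-\Theta(b_t(h_c))$ converges to a limit $s_*$. For $E>0$,
$$\mathcal T_E(z)=\frac2{E+z^2}+\frac{2c_3z}{E+z^2}-\frac{4c_3z^3}{3(E+z^2)^2}+O(1),$$
and the two middle terms are odd in $z$. So for fixed $z'<0<z$, as $E\downarrow0$,
$$\int_{z'}^z\mathcal T_E=\frac{2\pi}{\sqrt E}+\Theta(z')-\Theta(z)+O(z+|z'|)+o(1).$$
Set $K_\star:=2\pi/\sqrt{\mathsf e}$ and $C_0:=e^{s_*}$. By Lemma \ref{linear}, $\log\xi=s_*+2\pi/\sqrt E+o(1)$. Now use \eqref{time} with $t$ fixed, let $h\downarrow h_c$, and then let $t\to\infty$. Uniformly for $b_{t'}$ in compact subsets of $[-b_*,0)$, we obtain
$$\log(t'/\xi)=\Theta(b_{t'})+O(|b_{t'}|^{0.9})+o(1).$$
For large $S$, let $\mathsf b(S)$ be the small negative solution of $\Theta(\mathsf b)=-S$, and define $\mathsf a(S)$ by $\cE(\mathsf a,\mathsf b)=0$. These functions have the stated asymptotics. The last display and the monotonicity of $b_t$ give the estimate on $b_t$, and \eqref{almost} then gives the estimate on $a_t$.\qed

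\section{Proof of Proposition \ref{compare}}\label{seccomp}

We first fix a small $\gep>0$, then a large integer $M=e^S$, and finally let $h_1,h_2$ tend to the critical points. The notation $o(1)$ refers to this last limit. Constants may depend on $\varphi,\vartheta_1,\vartheta_2$. A dependence on $\gep$ is indicated by a subscript.

\subsection{A common block model}

Let $L:=\lceil\exp((2\log S)^3)\rceil$. We cut the system of model $i$ into $M$ blocks of length $n_i=t_iL^4$, where $t_1:=\lceil N_1/(ML^4)\rceil$ and $t_2:=\lfloor N_2/(ML^4)\rfloor$. With these roundings, and since $\varphi$ is positive and uniformly continuous, we may assume that $N_i=Mn_i$.

By Proposition \ref{flow}, at scale $t_i$ we have $a\asymp S^{-2}$ and $b\asymp-1/S$, and the two values of $q$ differ by $O(S^{-2})$. So Section \ref{secjump} applies to both models, with the same $L$, the same $\gamma$, and $X\in[2S,3S]$. Note that $\rho=O(\sigma/S)$, where $\sigma=O((\log S)^3)$.

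Let $\cB^{(i)}_k$ be the restriction of $\cZ^{(i)}_{n_i,h_i}$ to $(k-1,k]^2$. For measures $\cB_1,\dots,\cB_M$ on these squares, define
$$\Phi(\cB):=M^{-(1+\alpha)}\sum_{m\ge0}\ \sum_{k_0<\dots<k_m}\int\varphi\Big(\frac{x_0}M,\frac{y_m}M\Big)\prod_{j=1}^m\big(\gep\vee(x_j-y_{j-1})\big)^{-(1+\alpha)}\prod_{j=0}^m\cB_{k_j}(dx_j,dy_j).$$
The true partition function has the same form, with the kernel $K(nz)/\kk(n)$ in place of $(\gep\vee z)^{-(1+\alpha)}$. By \eqref{hypK},
\begin{equation}\label{lower2}
\cZ^{(2)}_{N_2,h_2}(\varphi)\ge(1-o(1))\,\Phi(\cB^{(2)}).
\end{equation}

For model $1$ we need a bound in the other direction. Let $\delta_k$ be the unit mass at the center $(k-\frac12,k-\frac12)$ of the $k$-th square.

\begin{lemma}\label{regul}
There are variables $D_1,\dots,D_M\ge0$, independent of each other and of $\cB^{(1)}$, such that $[D_k]_\gamma\le C\sqrt\gep\,S^{-3}$ and
$$\psi\big(\cZ^{(1)}_{N_1,h_1}(\varphi)\big)\le\psi\big(\Phi((\cB^{(1)}_k+D_k\delta_k)_k)\big)+o(1).$$
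\end{lemma}

\begin{proof}
We measure distances in units of $n=n_1$. Call a jump between different blocks \emph{short} if its length is less than $\gep$. Cut each path at its other jumps between different blocks. Each piece occupies consecutive blocks $k,\dots,k+m$. For the pieces with $m\ge1$ we use two bounds.
\begin{itemize}
\item A short jump whose ends are at distances $x,y\le\gep$ from the boundary has kernel at most $C(xy)^{-(1+\alpha)/2}\le C\gep^{0.8(1+\alpha)}(xy)^{-p}$.
\item Suppose that an end of the piece is at distance $x$ from the outer boundary of its block. Moving it to the center of block $k$ divides the kernel of the adjacent jump by at most
$$C\big((m+1)/(\gep\vee x)\big)^{1+\alpha}\le C(m+1)^{1+\alpha}\gep^{-0.1(1+\alpha)}x^{-p}.$$
It changes $\varphi$ by a bounded factor.
\end{itemize}
So we obtain an upper bound if we replace the total contribution of these pieces by $D_{k,m}\delta_k$, where
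$$D_{k,m}:=\big(C\gep^{0.6(1+\alpha)}\big)^m\prod_{j=k}^{k+m}R_j$$
and $R_j$ is the copy of $\kk(n)B_n$ in block $j$.

In each term of the resulting sum, the environment of block $j$ appears in at most one factor. Given all other variables, the sum is thus a constant plus increasing functions of that environment: one for $\cB_j^{(1)}$, and one for each $D_{k,m}$ that involves $R_j$. By Harris' inequality, $\psi$ can only increase if each $D_{k,m}$ receives its own independent copy of $R_j$. We do this for every $j$. We then drop the constraint that the pieces occupy disjoint sets of blocks.

This gives the claimed inequality, with $D_k:=\sum_{m\ge1}D_{k,m}$. By Lemma \ref{apriori} and \eqref{mfacts}, $\|R_j\|\le Ca$. Therefore
$$[D_k]_\gamma\le Ca\sum_{m\ge1}(C\sqrt\gep\,Xa)^m\le C\sqrt\gep\,S^{-3}.\qedhere$$
\end{proof}

\subsection{Replacing one block}

We replace $\cB_k^{(1)}+D_k\delta_k$ by $\cB^{(2)}_k$, one value of $k$ at a time, the two models being independent. Given the other blocks, $\Phi=\Phi_0+\int\Lambda\,d\cB_k$, where $\Phi_0\ge0$ and $\Lambda$ is a function on the $k$-th square. Let $\Lambda_0$ be its value at the center. The definition of $\Phi$ gives the following properties.
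\begin{itemize}
\item[(a)] The function $\log\Lambda$ is $C_\gep$-Lipschitz, and $\Lambda(x,x)\ge c\Lambda_0$ on the middle half of the block.
\item[(b)] We have $cM^{-(1+\alpha)}\le\Lambda_0\le C(1+\Phi_0)$.
\end{itemize}
For the upper bound in (b), delete the center from each path, and use $zz'\ge\frac14(z+z')$ for $z,z'\ge\frac12$.

\begin{lemma}\label{oneblock}
Let $\gep$ be small and then $S$ be large. If $\Lambda$ satisfies {\rm(a)} and {\rm(b)} with $\Phi_0\le2S$, then, for $h_1,h_2$ close to the critical points and uniformly in $\Lambda$,
$$\psi\Big(\int\Lambda\,d\cB_k^{(1)}\Big)+\psi(\Lambda_0D_k)\le\psi\Big(\int\Lambda\,d\cB_k^{(2)}\Big).$$
\end{lemma}

\begin{proof}
Let $t_i':=t_iL^2$ and $q_i:=q_{t_i'}$, and put
$$P_i:=\tilde a_i\int\Lambda(x,x)^{q_i}\,dx,\qquad\tilde a_i:=r_{t_i'}\,n_i\,\kk(n_i)^{q_i}.$$
We show that $P_2$ exceeds $P_1$ by a relative amount of order $1/S$, and that every other contribution is smaller.

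\emph{The gain.} The ratio $t_i'/\xi_i$ tends to $\exp(-S-2\sigma+\log\vartheta_i)$. Proposition \ref{flow} and \eqref{scaling} give
$$\log(\tilde a_2/\tilde a_1)\ge S^{-1}\log(\vartheta_2/\vartheta_1),\qquad0\le q_1-q_2\le CS^{-2}.$$
Since $\Lambda\le C_\gep S$, we have $\Lambda^{q_2}\ge\Lambda^{q_1}(1-C_\gep S^{-2}\log S)$. Hence
\begin{equation}\label{gain}
P_2\ge(1+c/S)\,P_1 .
\end{equation}
Since $|\log\Lambda|\le CS$, changing an exponent by $O(1/S)$ changes a power of $\Lambda$ by a bounded factor. So $P_1\asymp P_2$, and by (a) and Lemma \ref{regul},
\begin{equation}\label{extra}
\psi(\Lambda_0D_k)\le\Lambda_0^\gamma[D_k]_\gamma\le C\sqrt\gep\,P_1/S .
\end{equation}

\emph{The expansion.} By (a), at the cost of a negligible relative error, we may assume that $\Lambda$ is constant on squares of side $1/L$. We apply Section \ref{secjump} to the lattice function $\kk(n_i)\Lambda$. Its parameter $P$ satisfies $P\asymp_\gep P_1$ and $e^{-2S}\le P\le C_\gep S^{q_c-2}$.

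First keep only the jumps of length at most $t_i'$, and cut the block into $L$ intervals of length $t_i'L$. We get a sum of $L$ independent terms, plus the paths that cross one of $L-1$ edges. The two estimates of Proposition \ref{stable} show that $\psi$ of this truncated quantity equals $P_i(1+O(P_i))$, up to a negligible relative error. Proposition \ref{onejump} restores the longer jumps:
$$\psi\Big(\int\Lambda\,d\cB_k^{(i)}\Big)=P_i+Q_i+O_\gep\big(P(P+\rho^2)\big).$$
In rescaled units, $Q_1$ and $Q_2$ are the same sum of terms $\Gamma_{\Xi_i}(\cdot,\cdot,\cdot)$, with the same arguments. Only the stable variables $\Xi_i:=\kk(n_i)\Xi$ differ.

By \eqref{scaling} and Proposition \ref{flow}, the Laplace exponents $z_1(\mu)$ and $z_2(\mu)$ of these variables have prefactors in ratio $1+O(1/S)$, and their indices differ by $O(S^{-2})$. So $z_2/z_1=1+O(S^{-1/2})$ when $|\log z_1|\le S^{3/2}$. Outside this range, $1\wedge z_i\le e^{-c\sqrt S}z_1^{\gamma/q}$, where $q$ is the index of $\Xi_1$. The hypothesis of Lemma \ref{gamma}(ii) therefore holds with the small parameter $CS^{-1/2}$. With \eqref{sums}, this gives $|Q_1-Q_2|\le C_\gep S^{-(1-q_c)/2}P\rho$.

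Since $q_c<1$, all these errors are $O_\gep(P_1S^{-1-c})$. We choose $\gep$ so that \eqref{extra} is at most half of the gain in \eqref{gain}, and then take $S$ large.
\end{proof}

Conditionally on the other blocks, a replacement cannot decrease $\psi(\Phi)$ if $\Phi_0\le2S$, by Lemma \ref{oneblock}. If $\Phi_0>2S$, it decreases $\psi(\Phi)$ by at most $e^{-2S}$. After $M$ replacements, Lemma \ref{regul} and \eqref{lower2} give
$$\limsup\psi\big(\cZ^{(1)}_{N_1,h_1}(\varphi)\big)\le\liminf\psi\big(\cZ^{(2)}_{N_2,h_2}(\varphi)\big)+Me^{-2S}.$$
The last term equals $1/M$, and we let $M\to\infty$.\qed

\section{Proof of auxiliary results}\label{secaux}

\subsection{Proof of Proposition \ref{limitprop}}

The first claim follows from \eqref{deff}. The second is unaffected by the dilations $D_\vartheta$, so we prove it for $\cZ$. Let $L:=\lceil\exp((2\log|\log T|)^3)\rceil$, $t:=\lfloor T\xi/L^4\rfloor$ and $n:=tL^4$. We let $h\downarrow h_c$ and then $T\downarrow0$.

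By Proposition \ref{stable}, $A_n^t/(rn)^{1/q}$ converges in law to the standard stable variable of index $q_c$. By Lemma \ref{apriori} with $X=\sigma$, the variable $(A_n-A_n^t)/(rn)^{1/q}$ tends to $0$ in probability. Finally, \eqref{scaling} and Proposition \ref{flow} give
$$rn\,\kk(n)^q\sim\frac{2\,\Gamma(1-q_c)}{(\log T)^2},\qquad\frac1q=1+\alpha+O\Big(\frac1{|\log T|}\Big).$$
Since $\kk(\xi)\sim T^{1+\alpha}\kk(n)$, the claim follows.\qed

\subsection{Proof of Corollary \ref{polymer}}

Cut $(0,1]$ into $m$ equal intervals, and let $U$ be the union of some of them. Decompose the paths with $\tau/N\subset U$ according to the components of $U$ that they visit. These components are at positive distance from one another. Up to a factor $1+o(1)$, the total weight of these paths, multiplied by $\kk(N)$, is thus a finite sum of multiple integrals of continuous kernels against $\cZ_{N,h_N}$.

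The normalization is $\cZ_{N,h_N}((0,1]^2)$, whose limit is almost surely positive by Proposition \ref{limitprop}. By Theorem \ref{main}, the probabilities $\mathbf P_{N,h_N}(\tau/N\subset U)$ converge jointly in law, to functions of $\cZ^\vartheta$. By inclusion and exclusion, they determine the law of the set of visited intervals. The union of these intervals is within Hausdorff distance $1/m$ of $\tau/N$, and we conclude by letting $m\to\infty$.\qed

\end{document}
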